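# Generalized Ordinary Loci and the Arthur–Ramanujan Conjecture for Definite Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a totally real number field, compact at all real places. We prove that at every finite place where $G$ splits, each unramified component of an automorphic representation of $G$ is of Arthur type. In particular, such a component is tempered if it is generic. Nothing is assumed about the weight or the other local components, and $G$ can be of any type, including $F_4$, $E_6$, $E_7$, and $E_8$.

The proof uses projective varieties in characteristic $p$ which parametrize abelian varieties endowed with cycles, and which exist even when $G$ has no Shimura variety. Their ordinary strata detect Satake parameters, and the hard Lefschetz theorem produces Arthur's $SL_2$.

**Key words**: abelian varieties, crystalline cycles, ordinariness, deformation spaces, motives, algebraic modular forms, central sheaves, and the Ramanujan conjecture.

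**MSC 2000**: 11F70, 11G10, 11G18, 14F20, 14F30, 14G35, 14L05, and 22E55.

## 1. Introduction

Let $F$ be a totally real number field. Let $G$ be a connected reductive group over $F$ which is *definite*, i.e., $G(F\otimes\mathbb R)$ is compact. Let $\mathfrak p$ be a prime of $F$ at which $G$ splits, with residue field $\mathbb F_q$ of characteristic $p$. An irreducible unramified representation of $G(F_{\mathfrak p})$ has a Satake parameter $s$ in the complex dual group $\hat G$.

**1.1. Definition.** We say $s$ is of *Arthur type* if
$$s=s_0\,\psi\bigl(\mathrm{diag}(q^{1/2},q^{-1/2})\bigr),$$
where $\psi:SL_2\to\hat G$ is a homomorphism and $s_0$ lies in a compact subgroup of its centralizer.

The general form of the Ramanujan conjecture, due to Arthur [Ar1] and formulated in this way by Clozel [Cl1], predicts that unramified components of discrete automorphic representations have this form.

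**1.2. Main Theorem.** *Let $\pi$ be an automorphic representation of the definite group $G$. If $G$ splits at $\mathfrak p$ and $\pi_{\mathfrak p}$ is unramified, then the Satake parameter $s$ of $\pi_{\mathfrak p}$ is of Arthur type.*

**1.3. Corollary.** *(a) If $\pi_{\mathfrak p}$ is generic, then it is tempered.*

*(b) Each eigenvalue of $s$ in a representation of $\hat G$ is an algebraic number whose conjugates all have the same absolute value $q^{i/2}$, with $i\in\mathbb Z$.*

For inner forms of split groups, and so for all groups of type $G_2$, $F_4$, $E_7$, or $E_8$, this covers every unramified component. We do not treat places where $G$ is not split. We also do not prove the further prediction that $\psi$ is independent of $\mathfrak p$.

**1.4. On literature.** For classical groups, such statements are obtained by transfer to $GL_n$ [Ar2] and from the cohomology of Shimura varieties (see [Cl2]). The role of the hard Lefschetz theorem goes back to [Ar1] and [Ko2]. Over function fields the conjecture was recently settled for cusp forms on split semisimple groups in [OA3]; see also [GLR] and [UAR]. We know of no earlier proof of 1.2 for $F_4$, $E_6$, $E_7$, or $E_8$.

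Vasiu [Va] develops the ordinary theory of abelian varieties endowed with crystalline cycles. Our varieties parametrize objects of this kind, but the cycles need not lift to characteristic $0$. The following ideas are borrowed.

- Tensor products of abelian schemes in characteristic $p$, formed from different lifts, are due to Bültel [Bü1], [Bü2].
- The deformation in 4.7 is modeled on Faltings' construction [Fa, §7].
- Section 3 adapts methods of Kottwitz [Ko1] and Labesse [Lab].
- The operators of Section 6 come from V. Lafforgue, Xiao, and Zhu ([LZ], [XZ], [Zh]). The use of the derived Satake category for the Arthur conjectures is from [GLR].

We use two theorems from preprints of 2026: the Hodge conjecture for CM abelian varieties [OA1], and the algebraicity of specialized Hodge classes [OA2]. They enter only through Theorem 4.1.1; see [Mi4] for an account.

**1.5. On contents.** Section 2 gathers preliminaries. Section 3 makes $\mathfrak p$ very ramified without changing the problem. Section 4 constructs the varieties. Section 5 identifies the virtual cohomology of their ordinary strata with a space of automorphic forms. Section 6 bounds the degrees in which a given parameter can occur. Section 7 shows that these two results conflict unless $s$ is of Arthur type.

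## 2. Preliminaries

**2.1. Conventions and a first reduction.** The central character of $\pi$ is unitary. Thus $s$ is of Arthur type if and only if its image in $\hat G^{\rm ad}$ is. Let $f\in\pi$ be spherical at $\mathfrak p$, with $f(g)\ne0$. Then $x\mapsto f(xg)$ is an automorphic form on the simply connected cover of $G^{\rm der}$. It is a spherical eigenform, for a suitable hyperspecial subgroup, and its parameter is that image. So from now on $G$ is semisimple and simply connected.

Let $O$ be the ring of integers of $F_{\mathfrak p}$, $\varpi$ a uniformizer, $e$ the absolute ramification index, and $k=\bar{\mathbb F}_q$. Choose a Chevalley model such that $\pi_{\mathfrak p}$ is spherical for $K=G(O)$. Let $T$ be its split maximal torus, $\mathcal W$ the Weyl group, and $I\subset K$ a standard Iwahori subgroup. Put $\Lambda=X_*(T)$ and $\hat T=\mathrm{Hom}(\Lambda,\mathbb C^\times)$. The dominant chamber is one of the two opposite chambers determined by $I$; the choice matters only in 6.3. Norms come from the Killing form of $\hat{\mathfrak g}$. We fix $\ell\neq p$ and $\bar{\mathbb Q}_\ell\cong\mathbb C$.

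For an algebraic representation $\xi$ of $G(F\otimes\mathbb C)$ and a compact open subgroup $K_f$, let $\mathbb M(\xi,K_f)$ be the finite dimensional space of $G(F)$-equivariant functions $G(\mathbb A_f)/K_f\to\xi$ (see [Gr]).

**2.2. Parameters.** For $s\in\hat T$ define $h(s)$ by $|\mu(s)|=q^{\langle\mu,h(s)\rangle/2}$ for $\mu\in\Lambda$. For a nilpotent $N\in\hat{\mathfrak g}$, let $h_N$ be its dominant Jacobson–Morozov cocharacter. Put
$$r(s)=\max\{|h_N|:\ \mathrm{Ad}(s)N=qN\}.$$

**2.2.1. Lemma.** *We have $r(s)\le|h(s)|$, with equality if and only if $s$ is of Arthur type.*

*Proof.* Let $\mathrm{Ad}(s)N=qN$. By [KL, 2.4] there is a $\psi$ attached to $N$ such that $s_0=s\,\psi(\mathrm{diag}(q^{-1/2},q^{1/2}))$ centralizes $\psi$. The centralizer of an $\mathfrak{sl}_2$ is orthogonal to it. Hence $|h(s)|^2=|h_N|^2+|h(s_0)|^2$. Finally, $h(s_0)=0$ means that $s_0$ is compact. ∎

Let $\mathfrak m_s\subset\mathcal O(\hat G)^{\hat G}$ be the maximal ideal of $s$. Let $\mathfrak J\subset\mathcal O(\hat G\times\hat{\mathfrak g})$ be the ideal of the equations $\mathrm{Ad}(g)x=qx$. Put $R_s=\mathcal O(\hat G\times\hat{\mathfrak g})/(\mathfrak J,\mathfrak m_s)$. Let $U_\mu$ be the irreducible $\hat{\mathfrak g}$-module of highest weight $\mu$.

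**2.2.2. Lemma.** *Let $N\in\hat{\mathfrak g}\otimes R_s$ be the image of $x$ under an equivariant linear endomorphism of $\hat{\mathfrak g}$. For each $\epsilon>0$ there is a $C$ such that, for all $\mu$, we have $N^i=0$ on $U_\mu\otimes R_s$ whenever $i>(r(s)+\epsilon)|\mu|+C$.*

*Proof.* At a closed point of $R_s$, the semisimple part of $g$ is conjugate to $s$ and multiplies $N$ by $q$. So $N^i$ vanishes on $U_\nu$ modulo the nilradical for $i>r(s)|\nu|$. Let the $c$-th power of the nilradical be zero.

Fix $D>0$ and put $l=\lceil|\mu|/D\rceil$. By rounding the coordinates of $\mu/l$, write $\mu$ as a sum of $l$ dominant weights $\nu_j$ of $\hat{\mathfrak g}$ with $|\nu_j|\le D+C_0$, where $C_0$ depends only on $\hat{\mathfrak g}$. Put $n=\lfloor r(s)(D+C_0)\rfloor$.

On $\bigotimes U_{\nu_j}\supset U_\mu$, the operator $N$ is a sum of $l$ commuting operators whose $(n+1)$-th powers vanish modulo the nilradical. Hence $N^i=0$ for $i>ln+c(n+1)$. Take $D$ large. ∎

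**2.3. The affine Hecke algebra.** Let $\mathbb H$ be the affine Hecke algebra over $\mathbb Z[\mathbf v^{\pm1}]$. It acts on $I$-fixed vectors with $\mathbf v=q^{1/2}$. For dominant $\mu$, let $T_\mu$ correspond to $I\varpi^\mu I$ and put $\theta_\mu=\mathbf v^{-\langle2\rho,\mu\rangle}T_\mu$. Extend $\theta$ multiplicatively to $\Lambda$. With $\alpha$ running through the positive coroots, put
$$\Pi=\prod(1-\mathbf v^{-2}\theta_{-\alpha}),\qquad\Delta=\prod(1-\theta_{-\alpha}).$$
We say $\chi\in\hat T$ *occurs* for $(F,\mathfrak p)$ if it is an eigencharacter of the $\theta_\mu$ on some $\mathbb M(\xi,K^{\mathfrak p}I)$. Here $K^{\mathfrak p}$ can always be shrunk.

**2.3.1. Lemma.** *(a) We can write $\Pi=\sum_jx_j1_{K_j}y_j$ with $x_j,y_j\in\mathbb H$ and hyperspecial subgroups $K_j\supset I$.*

*(b) A conjugate $s\in\hat T$ of the parameter of $\pi_{\mathfrak p}$, with $h(s)$ dominant, occurs.*

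*Proof.* Let $\mathbb H'$ be the extended algebra, attached to the coweight lattice $\Lambda'$. It acts faithfully on $\mathbb H'1_K=\mathbb Z[\mathbf v^{\pm1}][\Lambda']$. Up to a power of $\mathbf v$, the element $1_K$ acts by Macdonald's operator $f\mapsto\sum_{w\in\mathcal W}w(f\Pi/\Delta)$.

The pairing $\sum_ww(ab/\Delta)$ on the free $\mathbb Z[\Lambda']^{\mathcal W}$-module $\mathbb Z[\Lambda']$ is perfect [KL, 1.6]. Take dual bases $(a_j)$, $(b_j)$, homogeneous for $\Lambda'/\Lambda$. Then $\sum a_j1_Kb_j$ equals $\Pi$ up to a power of $\mathbf v$. We have $a_j\in\mathbb H\omega_j$ and $b_j\in\omega_j^{-1}\mathbb H$ with $\omega_j$ of length zero. This gives (a), with $K_j=\omega_jK\omega_j^{-1}$.

If $h(s)$ is dominant, then $\Pi(s)\ne0$. Suppose $s$ is not an eigencharacter on $\pi_{\mathfrak p}^I$. Choose $f\in\mathbb C[\Lambda]$ which kills $\pi_{\mathfrak p}^I$, vanishes on $\mathcal Ws\setminus\{s\}$, and has $f(s)\ne0$. Then $1_Kf\Delta1_K$ kills $\pi_{\mathfrak p}^K$. But it acts there by a non-zero multiple of $\sum_w(f\Pi)(ws)\ne0$. This proves (b). ∎

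**2.4. Lemma.** *Let $L\supset F_{\mathfrak p}$ be a complete discretely valued field with an isometric automorphism $\vartheta$, acting on the Chevalley group $G(L)$. Let $J$ be a $\vartheta$-stable group between the Iwahori subgroup and its pro-unipotent radical, and put $T_J=J\cap T(L)$. Let $t\in T(L)$ have regular dominant valuation.*

*(a) Each element of $JtJ$ is $\vartheta$-conjugate under $J$ to an element of $tT_J$.*

*(b) If $g\in G(L)$ and $g^{-1}t'\vartheta(g)=t''$ with $t',t''\in tT_J$, then $g\in T(L)$.*

*Proof.* (a) We have $JtJ=J_+tT_JJ_-$, where $t^{\pm1}$ contracts the unipotent group $J_\pm$. The element $ut'\bar u$ is $\vartheta$-conjugate to $t'\bar u\vartheta(u)$. By the Iwahori factorization this has the same shape, with $u$ deeper in the congruence filtration. Iterating, we remove $u$. We then remove $\bar u$ in the same way.

(b) For all $n\in\mathbb Z$ we get $\vartheta^n(g)=t_n'^{-1}gt_n''$, where $t_n',t_n''$ have the valuation of $t^n$. The left side is bounded. So $g$ centralizes the regular cocharacter given by the valuation of $t$. ∎

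**2.5. Lemma.** *Let $S$ be a definite torus over $F$, and let $y$ be an object over $\mathbb A_F$ of a gerbe banded by $S$.*

*(a) After push-out by $2:S\to S$, the object $y$ is isomorphic to an object defined over $F$.*

*(b) Let $F'/F$ be totally real of odd degree. Suppose that over $\mathbb A_{F'}$ the object $y$ is the twist of an $F'$-object by a class in $2H^1(\mathbb A_{F'},S)$. Then $y$ is isomorphic to an object defined over $F$.*

*Proof.* Comparing $y$ with an object over $\bar F$ gives the usual obstruction in $H^1(F,S(\bar{\mathbb A})/S(\bar F))$. It vanishes exactly when $y$ is isomorphic to an $F$-object, and it is compatible with push-out, twisting, and restriction. By Tate–Nakayama duality, this group is the torsion in the Galois coinvariants of $X_*(S)$. Complex conjugations act by $-1$, so the group is killed by $2$. This gives (a). In (b) the obstruction vanishes over $F'$, so it is also killed by $[F':F]$. ∎

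## 3. Base change

**3.1. Proposition.** *Suppose $\chi$ occurs for $(F,\mathfrak p)$. Let $m$ be an odd prime.*

*(a) There is a cyclic extension $F'/F$ of degree $m$, inert at $\mathfrak p$, for which $\chi^m$ occurs.*

*(b) If $m\mid q-1$, there is one, totally ramified at $\mathfrak p$, for which $\chi$ occurs.*

*Proof. Step 1: the choices.* By the Grunwald–Wang theorem, choose $F'$ with the required behavior at $\mathfrak p$. We make it split at the other places which divide $m$ or at which the level is not hyperspecial. It is totally real. Let $\sigma$ generate its Galois group, and let primes mark objects attached to $F'$.

At split places take the product level. At inert places $v\neq\mathfrak p$ take the hyperspecial level. At ramified places $v\ne\mathfrak p$ take the first congruence subgroup $K'_v$, and shrink $K_v$ to its $\sigma$-invariants.

In case (a), put $f=m$ and $J=I$. In case (b), put $f=1$, take $\varpi=N\varpi'$, and let $J\subset I$ have torus part $NT(O')$. Let $\xi'=\xi^{\boxtimes m}$, with $\sigma$ permuting the factors. We claim that for regular dominant $\mu$
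$$\mathrm{tr}\bigl(1_{J\varpi^{f\mu}J}\mid\mathbb M(\xi,K^{\mathfrak p}J)\bigr)=\mathrm{tr}\bigl(T'_\mu\sigma\mid\mathbb M(\xi',K'^{\mathfrak p}I')\bigr).\tag{1}$$
Both sides are linear combinations of characters of the semigroup of such $\mu$. On the left, $\mu\mapsto q^{f\langle\rho,\mu\rangle}\mu(\chi)^f$ has a positive coefficient. So (1) implies the Proposition.

*Step 2: the two sums.* The left side of (1) counts $G$-torsors over $F$, trivial at infinity, with an automorphism $\gamma$ and a level structure. The level structure is fixed by $\gamma$ away from $\mathfrak p$, and is moved by the given double coset at $\mathfrak p$. Here we use the Hasse principle. The right side counts in the same way torsors over $F'$ with a $\sigma$-semilinear automorphism $\delta$; we then put $\gamma=\delta^m$.

By 2.4, the stable class of $\gamma$ is regular semisimple. It is defined over $F$, and it determines a torus $S$ with an element $\gamma\in S(F)$. On either side, its contribution is
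$$\mathrm{tr}\,\xi(\gamma)\cdot\mathrm{vol}\bigl(S(F)\backslash S(\mathbb A_f)\bigr)\sum_x\prod_vO_v(x).$$
Here $x$ runs through the torsors with an automorphism of that class. For finite $v$, $O_v(x)$ is the (twisted) orbital integral which counts level structures. For real $v$, it is $1$ or $0$ according as the torsor is trivial or not.

We may assume that one of the two contributions has a non-zero term. Then $S$ is definite. At $\mathfrak p$ it is split and $\gamma$ is a norm. At the other finite places $\gamma$ is compact, and it is topologically unipotent at those which ramify in $F'$.

Let $\Gamma=\mathrm{Gal}(\bar F/F)$ and $\tilde\Gamma=\{(g,n)\in\Gamma\times\mathbb Z:\ g|_{F'}=\sigma^n\}$. An object on the right is a $G(\bar F)$-torsor with a semilinear action of $\tilde\Gamma$ in which $(1,m)$ acts by $\gamma$. The cocycles $\zeta:\tilde\Gamma\to S(\bar F)$ with $\zeta(1,m)=\gamma$ are the $F$-objects of a gerbe banded by $S$. Dividing the action by such a $\zeta$ gives an equivalence with the objects on the left. So it suffices to find a $\zeta$ which preserves every $O_v$.

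*Step 3: local cocycles.*

(i) If $v$ splits, take $\zeta_v=\gamma^{n/m}$. This is projection to one factor, and it preserves $O_v$.

(ii) If $v\ne\mathfrak p$ ramifies, take $\zeta_v=(\gamma^{1/m})^n$, using the topologically unipotent root. A level structure is fixed by $\delta$ if and only if it is fixed by $\gamma$ and by the descent datum $\delta\gamma^{-1/m}$. As $H^1(\langle\sigma\rangle,K'_v)=1$, this preserves $O_v$.

(iii) If $v\ne\mathfrak p$ is inert, write its Frobenius as $\sigma^j$ with $j$ *even*. On the Weil group take $\zeta_v(g,n)=\gamma^{(n-j\deg g)/m}$. A power of $\gamma$ lies in the connected Néron model of $S$. So by Lang's theorem $\zeta_v$ is cohomologous, over the completed maximal unramified extension $\breve F_v$, to a locally constant cocycle.

By Lang's theorem again, level structures on the right are the $G(\breve O_v)$-orbits fixed by the given action. Those on the left are the orbits fixed by $\gamma$ and by the divided action. These are the same orbits, since $\zeta_v$ has values in $\gamma^{\mathbb Z}$.

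(iv) At $\mathfrak p$ a cocycle exists, as $\gamma$ is a norm. It is unique up to coboundaries, as $S$ is split. By 2.4 the two orbital integrals vanish together. Otherwise they are the volumes of the quotients of $T(F_{\mathfrak p})/NT(O')$ and of $T(F'_{\mathfrak p})/T(O')$ by $T(F_{\mathfrak p})$. If $T(O)$ has volume $1$, both are $1$ in case (a) and $m^{\dim T}$ in case (b).

*Step 4: a global cocycle.* Almost all $\zeta_v$ are integral, so they define an adelic object. Over $F'$ we have the global cocycle $\gamma^{n/m}$. It is isomorphic to $\zeta_v$ in cases (i), (ii), and (iv). In case (iii) the two differ by twice a class, because $j$ is even. Now 2.5(b) gives $\zeta$. ∎

**3.2. Corollary.** *Suppose the Main Theorem fails for $G$. Then there are a prime power $q$ and an $s\in\hat T$, with $h(s)$ dominant and $r(s)<|h(s)|$, such that $s$ occurs over totally real extensions of the base field, at primes with residue field $\mathbb F_q$ and arbitrarily large $e$.*

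*Proof.* Start from 2.3.1(b) and 2.2.1. Apply 3.1(a) with $m$ so large that $\alpha(s)^m=q^m$ implies $\alpha(s)=q$ for every root $\alpha$ of $\hat G$. Replacing $(s,q)$ by $(s^m,q^m)$ then changes neither $h(s)$ nor $r(s)$. Since $(q^m-1)/(q-1)$ is odd, we can now iterate 3.1(b). ∎

From now on $F$ runs through these fields, while $G$, $q$, and $s$ stay fixed.

## 4. Moduli of $G$-motives

**4.1. Motives.** We use the following results.

**4.1.1. Theorem** ([OA1], [OA2], [Mi1]–[Mi3]). *(a) The motives generated by abelian varieties over $k$ form a semisimple Tannakian category, with étale and crystalline realizations. Its band is the Weil-number protorus, whose characters are the germs of Weil numbers.*

*(b) This category has a polarization for which the Riemann forms of ample divisors are positive.*

*(c) A Hodge class on an abelian variety over $\bar{\mathbb Q}$ with good reduction specializes to the class of one rational algebraic cycle, in all these realizations at once.*

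Let $\mathcal C$ be the category of such motives of weight $0$, with coefficients in $F$, whose slopes are zero at the $p$-adic primes other than $\mathfrak p$. It has an étale realization over $\mathbb A^{\mathfrak p}_{F,f}$; at $p$-adic primes we take Frobenius invariants in the crystalline realization. At $\mathfrak p$ it has a realization in isocrystals over $\breve F_{\mathfrak p}$, with $q$-Frobenius $\varphi$. At each real place it has a fiber functor which takes positive forms to positive definite forms [DM, 4.27].

A *$G$-motive* is a tensor functor $M:\mathrm{Rep}_FG\to\mathcal C$ whose real realizations are trivial $G$-torsors.

Fix, over the original base field, a faithful representation $V$ of $G$ with a totally positive invariant quadratic form. As $G$ is definite, the condition at the real places says that the induced form on $M(V)$ is positive.

We choose $V$ with a Chevalley lattice $V_O$ for which $G\to GL(V_O)$ is a closed immersion. Choose $d\ge\max(2,\dim V)$ such that the invariant multilinear forms of degree at most $d$ define $G$ over $O$. This is possible by [Ki, 1.3.2] and Deligne's complement to it; duals are not needed, as $G\subset SL(V)$. Enlarging $d$, we may assume that in characteristic $0$ the $SL(V)$-orbit of these forms is closed.

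**4.2. Triples.** The letters $P,Q$ denote $I$ or a hyperspecial subgroup containing $I$. A *$P$-triple* $(M,\eta,\mathcal E)$ consists of a $G$-motive, a $K^{\mathfrak p}$-orbit of trivializations of its étale realization, and a $P$-lattice in its $G$-isocrystal. Its *position* is the relative position of $(\mathcal E,\varphi^{-1}\mathcal E)$. A *range* is a finite set of positions, closed for the Bruhat order.

For a perfect $k$-algebra $R$, the ramified Witt vectors satisfy $W_O(R)/\varpi^e=R[z]/z^e$. A Schubert variety is a closed subvariety of a variety of lattice chains in $V$, swept out by words of bounded length in affine root subgroups. These subgroups act by matrices whose entries are universal Laurent polynomials in the uniformizer. Hence, in a given range and for $e$ large, the perfect Schubert varieties are the same for $F_{\mathfrak p}$ and for $\mathbb F_q((z))$. So are the actions of the truncated parahoric groups and the convolution diagrams (cf. [Ka]).

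A pair of lattices in bounded position therefore defines a point of the equal characteristic Hecke stack $\mathrm{Hk}_{P,Q}=P\backslash LG/Q$, truncated as usual. For $P$ hyperspecial, let $\mathcal D$ be the line bundle on $\mathrm{Hk}_{P,P}$ given by the determinant of the second lattice relative to the first in $V\oplus V^\vee$.

**4.3. Basic Theorem.** *Fix a range. Let $e$ be large in terms of the range, $G$, and $V$. For a cofinal set of levels $K^{\mathfrak p}$, the $P$-triples in the range have no non-trivial automorphisms and are the $k$-points of a perfect projective scheme $X_P$. This scheme carries a universal $G$-isocrystal with a lattice, hence a map $\mathrm{loc}:X_P\to\mathrm{Hk}_{P,P}$, and lisse sheaves $\mathcal L_\xi$ attached to $\eta$. Moreover:*

*(a) Replacing $\mathcal E$, in a family, by a $Q$-lattice whose position is in the range defines a morphism to $X_Q$. For some $j$, the map $\mathcal E\mapsto\varphi^j\mathcal E$ is the Frobenius of a model over $\mathbb F_{q^j}$, and $\mathcal L_\xi$ is pure of weight $0$.*

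*(b) For $P$ hyperspecial, $\mathrm{loc}^*\mathcal D$ is ample.*

*(c) For $P$ hyperspecial and $\mu$ in the range, there is a smooth connected projective variety $B$ with an equivariant surjection $B\to\mathrm{Gr}_{\le\mu}$, whose pull-back $X_B$ under $\mathrm{loc}$ is the perfection of a smooth scheme of pure dimension $\dim B$.*

We construct $X_K$. The other hyperspecial subgroups are conjugate to $K$ under the adjoint group and are treated in the same way. The scheme $X_I$ is closed in the flag bundle of $\mathcal E/\varpi$ over $X_K$, for a larger range.

**4.4. Unitary moduli spaces.** Let $n=\dim V$. Fix $b$ so large that $\varpi^bV_O\subset gV_O\subset\varpi^{-b}V_O$ for all $g$ in the range; it will be enlarged in 4.7, independently of $F$. Put $a=\lfloor e/2\rfloor$ and assume $a>db$.

Choose a CM quadratic extension $E/F$, split at all $p$-adic primes, and a prime $\mathfrak P$ above $\mathfrak p$. Let $\Sigma$ be the set of the $e$ embeddings $E\to\bar F_{\mathfrak p}$ which induce $\mathfrak P$ and the identity of $\mathbb F_q$. Choose a CM type as follows:

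- it omits exactly $a$ elements of $\Sigma$, and contains no other embedding inducing $\mathfrak P$;
- above every other $p$-adic prime of $F$, it consists of the embeddings inducing one prime of $E$.

Let $A_0$ be an abelian variety of this type, with an $O_E$-action and a prime-to-$p$ polarization. For a polarized abelian scheme $A$ with a compatible $O_E$-action, put
$$V(A)=\mathrm{Hom}_{O_E}\bigl(H^1(A_0),H^1(A)\bigr).$$
We use this notation for the motive and for its realizations. It carries a hermitian form.

Choose an $O_E$-lattice $\mathbb V\subset V\otimes E$, self-dual above $p$, with $\mathfrak P$-component $V_O$. Let $t=(t_i)$ generate its invariant integral multilinear forms of degree at most $d$, and let $d_i$ be the degree of $t_i$. The stabilizer of $t$ in the unitary group is $G$. Let $K^{\mathfrak p}$ be the principal congruence subgroup of $\mathbb V$ of a level $\mathfrak n$, prime to $\mathfrak p$ and divisible by a large integer prime to $p$.

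We consider abelian schemes $A$ of dimension $n\dim A_0$ with an $O_E$-action, a prime-to-$p$ quasi-polarization, and a class $\eta$ modulo $\mathfrak n$ of isometries from $\mathbb V$ to the étale realization of $V(A)$ away from $\mathfrak p$. Outside $\Sigma\cup\bar\Sigma$ we require the Hodge filtration to be zero or everything, as for $A_0$. Let $H\supset\omega$ be the $\Sigma$-parts of $H^1_{\rm dR}(A)$ and of its Hodge filtration.

Let $\mathcal M$ be the moduli scheme over $k$ defined by $\varpi^{a+b}H\subset\omega\subset\varpi^{a-b}H$. It is finite over a Siegel moduli scheme. The slopes of $A[\mathfrak P^\infty]$ lie strictly between $0$ and $1$. This excludes toric degeneration, because the character group of the torus would be a non-zero $O_E$-lattice. So $\mathcal M$ is projective.

Order $\Sigma$ as $\iota_1,\dots,\iota_e$, with the $a$ omitted embeddings first. Over a large enough $p$-adic localization of a number ring, consider the splitting model [PR]. It classifies $A$ together with an $O$-stable filtration
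$$H=H_0\supset H_1\supset\dots\supset H_e=\omega$$
whose $i$-th quotient is locally free, with $O$ acting through $\iota_i$. We require rank $n$ for $i\le a-b$ and rank $0$ for $i>a+b$. The remaining $2b$ embeddings are called *free*. By Grothendieck–Messing theory, this scheme is étale locally an iterated Grassmann bundle, so it is smooth.

Its special fiber $\mathcal N$ maps properly onto $\mathcal M$, and *does not depend on the ordering*.

**4.5. Lemma.** *For $1\le j\le d$ there is an abelian scheme $A^{[j]}$ over $\mathcal N$ with an $O_E$-action, and there are isomorphisms $V(A^{[j]})\cong V(A)^{\otimes j}$ of the integral étale realizations and of the $F$-crystals. At each $k$-point they come from one isomorphism of motives.*

*Proof.* Choose $j$ orderings with disjoint sets of free embeddings. Let $\mathcal S$ be the product of the corresponding splitting models, with universal abelian schemes $A_1,\dots,A_j$. On $\mathcal S_{\mathbb C}$ form
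$$H^1(A_0)\otimes_{O_E}V(A_1)\otimes_{O_E}\dots\otimes_{O_E}V(A_j).\tag{2}$$
At each embedding of $E$, at most one $V(A_i)$ is not of type $(0,0)$. So (2) is a polarizable variation of type $\{(1,0),(0,1)\}$, and it defines an abelian scheme $A^{[j]}$. On each component this is a map of Shimura varieties, so it is defined over a number field. By Deligne's theorem on absolute Hodge cycles, after enlarging that field the identification with (2) holds for the étale local systems.

We recall that, on a smooth formal scheme over a $p$-adic discrete valuation ring, the étale realization of prismatic $F$-crystals is fully faithful [GR]. The first prismatic cohomology of an abelian scheme recovers its Dieudonné crystal [AL]. In our case it is locally free over $O_E$ tensored with the structure sheaf, as one checks on Dieudonné modules. Hence over any such base on which $A^{[j]}$ extends, its Dieudonné crystal is given by (2).

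Let $\mathcal S'$ be the closure of the graph of $A^{[j]}$ in the product of $\mathcal S$ with a Siegel moduli scheme. By the Néron–Ogg–Shafarevich criterion, $\mathcal S'\to\mathcal S$ is proper. Lift a $k$-point of $\mathcal S'$ to a discrete valuation ring and apply the previous paragraph. We find that its $p$-divisible group depends only on its image in $\mathcal S$.

So the Hodge line bundle is torsion on each reduced closed fiber of $\mathcal S'\to\mathcal S$ [Oo, §4]. It is also ample there, so the fibers are finite. By Zariski's main theorem $\mathcal S'=\mathcal S$. Thus $A^{[j]}$ extends to $\mathcal S$, and the previous paragraph applies to $\mathcal S$.

Now restrict to the diagonal $\mathcal N\subset\mathcal N^j=\mathcal S_k$. For the last assertion, lift a $k$-point to a $\bar{\mathbb Q}$-point of $\mathcal S$. Then use 4.1.1(c) and the compatibility of Hodge classes with the $p$-adic comparison isomorphism [Bl]. ∎

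**4.6. Construction of $X_K$; proof of 4.3(a) and (b).** An $O_E$-linear homomorphism $A_0\to A^{[d_i]}$ defines a multilinear form $u_i$ on $V(A)$. Let $Z$ be the reduced scheme over $\mathcal N$ of the tuples $u=(u_i)$ such that some isometry in $\eta$ takes $t$ to $u$. This condition is open and closed in the Hom scheme. It fixes the Rosati norms of the $u_i$, so $Z$ is finite over $\mathcal N$.

A $k$-point of $Z$ defines a $G$-motive $M$ with $M(V)\otimes E=V(A)$, together with a level structure. At such a point, therefore, the crystalline forms lie in the geometric orbit of $t$ after inverting $p$. The equations of this orbit can be checked at $k$-points, and the determinant form is an isomorphism of rank one isocrystals. So for $R$ perfect over $Z$, the forms define a $G$-torsor over $W_O(R)[1/p]$.

This torsor is trivial locally for the v-topology [An, §11], and $\mathrm{Gr}_G$ is closed in $\mathrm{Gr}_{GL(V)}$. Hence the locus $Z^\circ$ where the crystalline lattice at $\mathfrak P$, with its forms, is isomorphic to $(V_O,t)$ is closed. We give it the reduced structure. A point of $Z^\circ$ defines a $K$-triple, and
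$$\omega=\varpi^a\varphi^{-1}\mathcal E(V)/\varpi^e\mathcal E(V).\tag{3}$$

Conversely, take a $K$-triple bounded by $b$. The motive $M(V)\otimes_Fh^1(A_0)$ has weight $1$ and slopes in $[0,1]$. By 4.1.1(a) and Honda–Tate theory, it is $h^1$ of an abelian variety up to isogeny. The lattices single out $A$, and 4.1.1(b) polarizes it. For any filtration $H_\bullet$, the forms $M(t_i)$ are integral in all realizations, so by 4.5 they are homomorphisms. Thus every such triple arises from $Z^\circ$.

A triple is determined by its point of $\mathcal M$. Indeed, the forms on the motive $V(A)$ which are integral in all realizations make up a lattice with a positive definite quadratic form. Its denominators are bounded independently of $\mathfrak n$, and the norm of $u_i$ is that of $t_i$. Two choices of $u_i$ are congruent modulo $\mathfrak n$, so they are equal for $\mathfrak n$ large.

Let $X_K$ be the perfection of the image of $Z^\circ$ in $\mathcal M$. The étale and crystalline forms are constant on the fibers of the proper surjection from the perfection of $Z^\circ$ to $X_K$. So they descend [BS, §4]. This gives the universal objects. We then pass to the closed subscheme defined by the range.

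By Dieudonné theory over perfect rings [Lau], a change of lattice in a family gives an isogenous abelian scheme. This gives a morphism to $\mathcal M$, which lands in $X_K$ because it does so on $k$-points. Suppose $A_0$ and its structures are defined over $\mathbb F_{q^j}$. The relative Frobenius isogenies then identify the triple of $A^{(q^j)}$ with $(M,\eta,\varphi^j\mathcal E)$. The sheaf $\mathcal L_\xi$ is a summand of a tensor construction on $V(A)$, so it has weight $0$. This proves (a).

The determinant of $\mathcal E(V)$ is trivial. By (3) and its dual, the $\Sigma$ and $\bar\Sigma$ parts of the Hodge bundle have determinant $\mathrm{loc}^*\mathcal D$. The other parts have torsion determinants. The Hodge line bundle is ample, which proves (b).

**4.7. Proof of 4.3(c).** Take a Bott–Samelson variety $B=K\times^IP_1\times^I\dots\times^IP_l/I$ over $k$ which maps onto $\mathrm{Gr}_{\le\mu}$. Here the $P_i$ are minimal parahoric subgroups properly containing $I$.

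Choose $P_i$-stable lattices $V_O\supset V_i\supset\varpi^cV_O$. Refine both inclusions by $I$-stable lattices whose successive quotients are killed by $\varpi$. For $g_i\in P_i$ we get a chain $V_O\supset\dots\supset V_i=g_iV_i\supset\dots\supset\varpi^cg_iV_O$. Concatenate and rescale these chains. For $b\ge lc$ this gives an equivariant map from $B$ to the variety $\mathrm{Ch}$ of filtrations $H_\bullet$ of $V_O\otimes k[z]/z^e$.

As $Z^\circ$ is reduced, the trivializations of $(H,u)$ form a torsor $\mathcal T$ over it under the smooth group $G(k[z]/z^e)$. Let $X'_B$ be the quotient of $\mathcal T\times_{\rm Ch}B$ by this group. Its perfection maps properly and bijectively to $X_B$, so the two are isomorphic.

Let $x\in X'_B(k)$. Trivialize its crystalline lattice, and let $x_0\in B$ be the resulting point. On a first order deformation of $x$, the crystal trivializes $(H,u)$. This gives a linear map
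$$T_xX'_B\to T_{x_0}B.\tag{4}$$
It is injective, by Grothendieck–Messing theory and the rigidity of homomorphisms.

Near $x_0$, the variety $B$ has coordinates $y=(y_i)$ in which the universal element $g(y)$ is a product of constants and of root elements with arguments $y_i$. Read this product over $W_O(k)[[y]]$, and put $g'=g(y)g(0)^{-1}$.

Let $(D_0,F_0)$ be the Dieudonné module at $x$, and let $D_0^1$ be the inverse image of the Hodge filtration. Let $\sigma(y_i)=y_i^p$. Let $g'$ act on the $\Sigma$ and $\bar\Sigma$ parts, and trivially on the others. Put
$$D=D_0\otimes W(k)[[y]],\qquad D^1=g'\bigl(D_0^1\otimes W(k)[[y]]\bigr),\qquad F_D=(F_0\otimes\sigma)\circ g'^{-1}.$$
Above $\mathfrak p$ this is a nilpotent window. It defines a $p$-divisible group over $k[[y]]$, and morphisms of such windows are homomorphisms [Zi]. At the other $p$-adic primes the groups are étale or multiplicative, and they deform uniquely.

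By the Serre–Tate theorem we get a polarized abelian scheme over $k[[y]]$. The partial products of $g(y)$ give its filtration $H_\bullet$. The constant forms $u_i$ commute with Frobenius, because $g'$ lies in $G$. By 4.5 they are morphisms of windows, so the homomorphisms $A_0\to A^{[d_i]}$ lift.

We obtain $\mathrm{Spec}\,k[[y]]\to X'_B$. The matrix of $F_D$ is constant modulo $(y)^2$. So the crystalline trivialization is the given one to first order, and the composite with (4) is the identity on tangent spaces. The complete local ring at $x$ thus has embedding dimension at most $\dim B$ and surjects onto $k[[y]]$. Hence it is $k[[y]]$. ∎

## 5. The ordinary strata

Fix finitely many generators $\mu_i$ of the monoid of dominant elements of $\Lambda$. We call $\lambda$ *deep* if it is regular and all $\lambda-\mu_i$ are dominant. For deep $\lambda$ in the range, let $Y_\lambda\subset X_I$ be the locus of position $\varpi^\lambda$.

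By 2.4 and Lang's theorem, at a point of $Y_\lambda$ the isocrystal has a trivialization with $\varphi=\varpi^{-\lambda}\sigma$. This is the generalized ordinary form. The lattices of position $\varpi^\lambda$ in it are exactly the $\varpi^\nu I$ with $\nu\in\Lambda$.

Let $[\mu]$ replace $\nu$ by $\nu-\mu$. If $\mu$ and $\lambda-\mu$ are dominant, then lengths add. So there is, in families, a unique lattice $\mathcal E'$ such that $\mathcal E,\mathcal E',\varphi^{-1}\mathcal E$ are in successive positions $\lambda-\mu$ and $\mu$. We have $[\mu]\mathcal E=\varphi\mathcal E'$. By 4.3(a), $\Lambda$ acts on $(Y_\lambda,\mathcal L_\xi)$, and $[\lambda]$ is the map $\mathcal E\mapsto\varphi\mathcal E$.

**5.1. Theorem.** *Let $\lambda\in2\Lambda$ be deep. Then, as virtual representations of $\Lambda$,*
$$\sum_i(-1)^iH^i_c(Y_\lambda,\mathcal L)=\mathbb M(\xi,K^{\mathfrak p}I),$$
*where $\mu$ acts on the right by $q^{\langle\rho,\mu\rangle}\theta_\mu$. Here $\mathcal L$ is $\mathcal L_\xi$ or its dual, according to the convention for associated sheaves.*

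*Proof.* Fix $\mu_0$, and let $\mu=\mu_0+mj\lambda$ with $m$ large. The traces of $\mu$ on both sides are exponential sums in $m$. So it suffices to compare them for large $m$.

By Fujiwara's theorem [Fu], the trace on the left is a sum over the fixed points of $[\mu]$. These are the quadruples $(M,\eta,\mathcal E,\gamma)$ with $\gamma\in\mathrm{Aut}(M)$, $\gamma\eta=\eta$, and $\gamma[\mu]\mathcal E=\mathcal E$. We choose $\mathcal L$ so that the local term is $\mathrm{tr}\,\xi(\gamma)$.

Let $L$ be a CM field which is Galois over $F$. Let $S_L$ be the torus whose characters are the functions from the places of $L$ above $\mathfrak p$ to $2\mathbb Z$ which are odd under complex conjugation. A germ of Weil numbers is determined by its slopes, and all these functions occur as slopes. They define a Tannakian subcategory $\mathcal C_L\subset\mathcal C$ with band $S_L$. Each of our motives $M$ has values in some $\mathcal C_L$.

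The category $\mathcal C_L$ has an adelic fiber functor. It is given by the étale and real realizations and, at $\mathfrak p$, by $D\mapsto\bigoplus_iD^{\varphi=\varpi^i}$. This functor is already defined on the larger category in which $2\mathbb Z$ is replaced by $\mathbb Z$. By 2.5(a), on $\mathcal C_L$ it comes from a fiber functor over $F$.

By the Hasse principle, the $G$-motives in $\mathcal C_L$ are therefore the homomorphisms $S_L\to G$ over $F$, with $G(F)$ acting by conjugation. Their étale realization is the standard one. Their isocrystal is $\nu(\varpi)\sigma$, where $\nu$ is the slope cocharacter. A fixed point thus consists of:

- such a homomorphism, and an element $\gamma\in G(F)$ which centralizes it;
- a coset in $G(\mathbb A^{\mathfrak p}_f)/K^{\mathfrak p}$ fixed by $\gamma$;
- a coset $g\in G(F_{\mathfrak p})/T(O)$ with $g^{-1}\nu g=-\lambda$ and $g^{-1}\gamma g\in\varpi^\mu T(O)$.

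Conversely, suppose only that $\gamma\in G(F)$ and $g^{-1}\gamma g\in\varpi^\mu T(O)$. The centralizer $S$ of $\gamma$ is a definite torus, split at $\mathfrak p$. So it is split by a CM field. If $L$ contains that field, the slope cocharacter identifies $\mathrm{Hom}_F(S_L,S)$ with $2X_*(S)$. Hence exactly one homomorphism completes the data.

Let $L$ grow. By 2.4, the sum becomes the sum of $\mathrm{tr}\,\xi(\gamma)$ over the $G(F)$-classes of pairs $(\gamma,g)$, with $g\in G(\mathbb A_f)/K^{\mathfrak p}I$ and $g^{-1}\gamma g\in K^{\mathfrak p}I\varpi^\mu I$. This is the trace of $T_\mu$. ∎

## 6. Traces of Hecke categories

**6.1. The trace functor.** Let $D(P,Q)$ be the category of mixed $\ell$-adic complexes with bounded support on $\mathrm{Hk}_{P,Q}$ over $\mathbb F_q$. Every object has adjoints for the convolution $*$. For $\mathcal A\in D(P,P)$ supported in the range, put
$$\mathbb T^i(\mathcal A)=H^i(X_P,\mathrm{loc}^*\mathcal A\otimes\mathcal L),\qquad\mathbb T=\bigoplus_i\mathbb T^i.$$

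The categories $D(P,Q)$ do not depend on $F$. Each assertion below, for given $\lambda$ or $\mu$, uses finitely many of their objects and morphisms. *It is to be read for a range which contains all of these, and for $e$ correspondingly large.*

Let $\mathcal A\in D(P,Q)$ and $\mathcal B\in D(Q,P)$. By proper base change, $\mathbb T(\mathcal B*\mathcal A)$ is the cohomology of a space of chains $(\mathcal E',\mathcal E,\varphi^{-1}\mathcal E')$. By 4.3(a), the shift to $(\varphi\mathcal E,\mathcal E',\mathcal E)$ is an isomorphism onto the corresponding space for $\mathcal A*\mathcal B$. Together with the $\mathbb F_q$-structure of $\mathcal A$, it gives a natural isomorphism
$$c_{\mathcal A,\mathcal B}:\mathbb T(\mathcal A*\mathcal B)\to\mathbb T(\mathcal B*\mathcal A).$$
Shifting two steps at once is the same as shifting twice. The map $\mathrm{Fr}=c_{\mathcal A,1}$ has the geometric Frobenius as its $j$-th power. Weights will refer to $\mathrm{Fr}$ and $q$.

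**6.2. Operators.** For $f:\mathcal A*\mathcal U\to\mathcal U*\mathcal A'$, let $\langle f\rangle$ be the composite
$$\mathbb T(\mathcal A)\to\mathbb T(\mathcal A*\mathcal U*\mathcal U^\vee)\xrightarrow{f}\mathbb T(\mathcal U*\mathcal A'*\mathcal U^\vee)\xrightarrow{c}\mathbb T(\mathcal A'*\mathcal U^\vee*\mathcal U)\to\mathbb T(\mathcal A').$$
The properties of $c$ and the triangle identities give the following rules.

**(T1)** The pasting of $f$ and $f'$, along $\mathcal U*\mathcal U'$, gives $\langle f'\rangle\langle f\rangle$. If $\mathcal U=1$, then $\langle f\rangle=\mathbb T(f)$. The identity of $\mathcal U*\mathcal B*\mathcal U$ gives $c_{\mathcal U,\mathcal B}$.

**(T2)** For $u:\mathcal U\to\mathcal U'$ and $f:\mathcal A*\mathcal U'\to\mathcal U*\mathcal A'$, we have $\langle f\circ(1*u)\rangle=\langle(u*1)\circ f\rangle$.

**(T3)** Replacing $\mathcal U$ by $\mathcal U[2](1)$ multiplies $\langle f\rangle$ by $q^{-1}$.

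**6.3. Central sheaves.** We recall three facts in equal characteristic.

**(Z1)** There are monoidal functors $\mathcal Z_P:\mathrm{Rep}\,\hat G\to D(P,P)$ and isomorphisms $\beta:\mathcal A*\mathcal Z_Q(U)\cong\mathcal Z_P(U)*\mathcal A$, natural and multiplicative in both $\mathcal A$ and $U$. For $P$ hyperspecial, $\mathcal Z_P$ is the Satake functor, and on its image $\beta$ is the commutativity constraint ([Ga]; see [CHS] for general parahoric subgroups).

**(Z2)** For dominant $\mu$, let $\mathcal J_\mu$ be the extension by zero of $\bar{\mathbb Q}_\ell[\langle2\rho,\mu\rangle](\langle\rho,\mu\rangle)$ from $I\varpi^\mu I$. This extends multiplicatively to a family of perverse sheaves indexed by $\Lambda$. The sheaf $\mathcal Z_I(U)$ has a monoidal filtration with graded pieces $U(\mu)\otimes\mathcal J_\mu$, where $U(\mu)$ is the weight space. For $\mathcal A=\mathcal J_\lambda$, the map $\beta$ is filtered and induces the canonical isomorphisms $\mathcal J_\lambda*\mathcal J_\mu\cong\mathcal J_\mu*\mathcal J_\lambda$. See [AB, §3], where our dominant chamber is called antidominant.

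**(Z3)** For $P$ hyperspecial we have, compatibly with composition and convolution [BF],
$$\bigoplus_i\mathrm{Hom}\bigl(\mathcal Z_P(U),\mathcal Z_P(U')[2i](i)\bigr)=\bigl(\mathrm{Hom}(U,U')\otimes\mathcal O(\hat{\mathfrak g})\bigr)^{\hat G}.$$
Here $i$ is the polynomial degree. The geometric Ext groups are even and pure of Tate type, so these morphisms are defined over $\mathbb F_q$.

Put $\mathbf S_U=\langle\beta\rangle\in\mathrm{End}\,\mathbb T(\mathcal A)$. By (T1), (T2), and (Z1), these operators satisfy the relations of the representation ring $\mathcal O(\hat G)^{\hat G}$. For the same reasons they commute with every $\langle f\rangle$, hence with morphisms and with $c$. Let $\mathbb T(\mathcal A)_s$ be the generalized eigenspace for $\mathfrak m_s$; it is defined by finitely many $U$.

**6.4. Proposition.** *Let $h=h(s)$ be dominant, and let $\lambda$ be deep. Then $\mathbb T(\mathcal J_\lambda)_s$ has weights at most $\langle\lambda,h\rangle$. If $\lambda\in2\Lambda$ and $s$ occurs in $\mathbb M(\xi,K^{\mathfrak p}I)$, then its part of weight $\langle\lambda,h\rangle$ has positive Euler characteristic.*

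*Proof.* Up to an even shift and a twist, $\mathbb T(\mathcal J_\lambda)$ is $H_c^*(Y_\lambda,\mathcal L)$. Put $\phi_\mu=\langle\mathcal J_\lambda*\mathcal J_\mu\cong\mathcal J_\mu*\mathcal J_\lambda\rangle$. By (T1), $\phi_\mu$ is multiplicative in $\mu$, and it equals $q^{-\langle\rho,\mu\rangle}[\mu]^*$ for the generators $\mu_i$. So this equality holds for all $\mu$. Also $\phi_\lambda=\mathrm{Fr}$.

Convolution, cohomology, and $c$ are defined on filtered complexes. Filter $\mathcal Z_I(U)$ and $\mathcal Z_I(U^\vee)$ as in (Z2), and place $\mathcal J_\lambda$ in filtration degree $0$. The four maps defining $\mathbf S_U$ are then filtered. Their composite is an endomorphism of a complex concentrated in filtration degree $0$, so it equals its associated graded. This gives
$$\mathbf S_U=\sum_\mu\dim U(\mu)\,\phi_\mu.$$

Thus $\mathbb T(\mathcal J_\lambda)_s$ is the sum of the generalized $\phi$-eigenspaces for the $\chi\in\mathcal Ws$. The eigenspace of $\chi$ has weight $\langle\lambda,h(\chi)\rangle\le\langle\lambda,h\rangle$. If $\lambda\in2\Lambda$, then by 5.1 its Euler characteristic is the multiplicity of $\chi$ in $\mathbb M(\xi,K^{\mathfrak p}I)$. This is non-negative, and it is positive for $\chi=s$. ∎

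For the rest of this section, $P$ is hyperspecial and $\mathrm{IC}_\mu=\mathcal Z_P(U_\mu)$. Let $\kappa$ be the cup product with $c_1(\mathcal D)$.

**6.5. Lemma.** *For $i\ge0$, the map $\kappa^i:\mathbb T^{-i}(\mathrm{IC}_\mu)\to\mathbb T^i(\mathrm{IC}_\mu)$ is surjective.*

*Proof.* The fibers of $B\to\mathrm{Gr}_{\le\mu}$ over $\mathrm{Gr}_\mu$ have dimension $\dim B-\dim\mathrm{Gr}_\mu$. By 4.3(c), the locus of position $\mu$ in $X_P$ therefore has dimension at most $\dim\mathrm{Gr}_\mu$. This holds for every position, so $\mathrm{loc}^*\mathrm{IC}_\mu\otimes\mathcal L$ lies in perverse degrees $\le0$.

Over $k$, a shift of $\mathrm{IC}_\mu$ is a summand of the direct image of the constant sheaf on $B$. So a shift of our complex is a summand of the direct image of the pure sheaf $\mathcal L$ from $X_B$. By 4.3(c) and [BBD], our complex is $\bigoplus_{j\ge0}\mathcal P_j[j]$, where each $\mathcal P_j$ is a geometric summand of a pure perverse sheaf. By 4.3(b) and the hard Lefschetz theorem,
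$$H^{i+j}(\mathcal P_j)=\kappa^{i+j}H^{-i-j}(\mathcal P_j)\subset\kappa^iH^{j-i}(\mathcal P_j).\qquad∎$$

**6.6. Proposition.** *For each $\epsilon>0$ there is a $C$, independent of $\mu$ and $F$, such that $\mathbb T^i(\mathrm{IC}_\mu)_s=0$ for $i>(r(s)+\epsilon)|\mu|+C$. Hence the weights of $\mathbb T(\mathrm{IC}_\mu)_s$ are at most $(r(s)+\epsilon)|\mu|+C$.*

*Proof.* Let $f:\mathrm{IC}_\mu*\mathcal Z_P(U)\to\mathcal Z_P(U)*\mathrm{IC}_\mu[2i](i)$. By (Z3), it is an equivariant polynomial map $x\mapsto f(x)$. Define its *symbol* to be the partial trace
$$(g,x)\mapsto\mathrm{tr}_U\bigl(g\,f(x)\bigr)\in\mathrm{End}\,U_\mu.$$
By the Peter–Weyl theorem, symbols identify the direct sum of these spaces of morphisms, over all $i$ and all irreducible $U$, with
$$\mathcal R=\bigl(\mathrm{End}\,U_\mu\otimes\mathcal O(\hat G\times\hat{\mathfrak g})\bigr)^{\hat G}.$$
By (T2), $\langle f\rangle$ depends only on the symbol. We write $\Psi$ for the resulting linear assignment of operators to elements of $\mathcal R$. By (T1), it is linear over $\mathcal O(\hat G)^{\hat G}$, which acts on $\mathbb T$ through the $\mathbf S_U$.

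Apply (T2) to the tautological morphism $U\to(U\otimes\hat{\mathfrak g})[2](1)$, given by tensoring with $x$. Now $f=f(x,y)$ has an extra linear argument $y\in\hat{\mathfrak g}$. With (T3), we find that $\Psi$ kills
$$\mathrm{tr}_U\bigl(g\,f(x,\ x-q^{-1}\mathrm{Ad}(g)x)\bigr).$$
As $\hat G$ is reductive, these elements span $(\mathrm{End}\,U_\mu\otimes\mathfrak J)^{\hat G}$.

The line bundle $\mathcal D$ is multiplicative for convolution. So $c_1(\mathcal D)$ is a natural tensor derivation of degree $2$ of the Satake functor. By (Z3) and Tannaka duality, it is the action of an element $N(x)\in\hat{\mathfrak g}$ which depends linearly and equivariantly on $x$. Thus $\kappa^i=\Psi(N^i)$.

Let $i$ exceed the bound of 2.2.2. By reductivity, $N^i$ lies in $\mathfrak m_s\mathcal R+(\mathrm{End}\,U_\mu\otimes\mathfrak J)^{\hat G}$. With 6.5 we get $\mathbb T^i(\mathrm{IC}_\mu)=\mathfrak m_s\mathbb T^i(\mathrm{IC}_\mu)$, so its $s$-part is zero. Only the finitely many $i\le\dim\mathrm{Gr}_\mu$ need this argument; for larger $i$ the group vanishes by the bounds in the proof of 6.5.

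Finally, $\mathbb T^i(\mathrm{IC}_\mu)$ has weights at most $i$, by Deligne's theorem. ∎

## 7. Proofs of the main results

**7.1. Proof of the Main Theorem.** Suppose it fails. Take $q$ and $s$ as in 3.2, and write $h=h(s)$ and $r=r(s)<|h|$. For each field $F$ of 3.2, choose $\xi$ and a small level $K^{\mathfrak p}$ for which $s$ occurs.

Choose $\epsilon>0$ and a regular dominant $\lambda_0\in2\Lambda$, close in direction to $h$, such that
$$\langle\lambda_0,h\rangle>(r+2\epsilon)|\lambda_0|.\tag{5}$$
Let $\lambda$ be a large multiple of $\lambda_0$. The constants $C_1,C_2$ below are independent of $\lambda$ and $F$. We choose $F$ after $\lambda$, as in 6.1.

For $\mathcal A\in D(P,P)$ put
$$\tau(\mathcal A)=\sum_{i,w}(-1)^i\dim\bigl(\text{weight }w\text{ part of }\mathbb T^i(\mathcal A)_s\bigr)\,\mathbf v^w.$$
This is additive in triangles. It satisfies $\tau(\mathcal A*\mathcal B)=\tau(\mathcal B*\mathcal A)$, because $c$ commutes with $\mathrm{Fr}$ and with the $\mathbf S_U$.

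The Grothendieck ring of the complexes in $D(I,I)$ built from half-integral Tate twists of intersection complexes is $\mathbb H$. In it, $\mathbf v$ is the twist $(-1/2)$ and $\mathcal J_\lambda$ has class $\theta_\lambda$. So, within the range, $\tau$ is a $\mathbb Z[\mathbf v^{\pm1}]$-linear trace on $\mathbb H$. We estimate the degree of $\tau(\theta_\lambda\Pi)$ in two ways.

First, expand $\Pi$. Apart from $\theta_\lambda$, the terms of $\theta_\lambda\Pi$ are $\pm\mathbf v^{-2l}\theta_{\lambda'}$, where $\lambda-\lambda'$ is a sum of $l\ge1$ distinct positive coroots. These $\lambda'$ are deep, and $\langle\lambda',h\rangle\le\langle\lambda,h\rangle$. By 6.4,
$$\deg\tau(\theta_\lambda\Pi)=\langle\lambda,h\rangle.\tag{6}$$

Second, use 2.3.1(a). Write $1_{K_j}=\delta_j*\delta'_j$, where $\delta_j\in D(I,K_j)$ and $\delta'_j\in D(K_j,I)$ are the constant sheaves on $K_j$. Then
$$\tau(\theta_\lambda\Pi)=\sum_j\tau(\delta'_j\,y_j\,\theta_\lambda\,x_j\,\delta_j).$$
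The sheaf $\mathcal J_\lambda$ is perverse, of weights at most $0$. Convolution with a fixed complex changes supports, perverse degrees, and upper bounds on weights by bounded amounts. So each class on the right is an integral combination of classes $\mathbf v^w[\mathrm{IC}_\mu]$ with $w\le C_1$ and $|\mu|\le|\lambda|+C_1$. By 6.6,
$$\deg\tau(\theta_\lambda\Pi)\le(r+\epsilon)|\lambda|+C_2.\tag{7}$$

For $\epsilon|\lambda|>C_2$, the relations (5), (6), and (7) are contradictory. ∎

**7.2. Proof of Corollary 1.3.** (a) If the spherical representation $\pi_{\mathfrak p}$ is generic, then $\alpha(s)\ne q$ for every root $\alpha$ of $\hat G$ [Li]. So $\psi$ is trivial and $s$ is compact.

(b) The class of $s$ is algebraic, so we may take $s_0$ and $\psi$ over $\bar{\mathbb Q}$. Each Galois conjugate $s'$ of $s$ is, up to a central element of order at most $2$, the parameter of an automorphic representation of $G$ [Gr]. So $s'$ is of Arthur type. In the adjoint group we have $r(s')=r(s)$, and hence $|h(s')|=|h(s)|$. The identity in the proof of 2.2.1 shows that the corresponding conjugate of $s_0$ is compact modulo the center. It is also compact in the abelianization, since central characters are unitary. Thus all conjugates of the eigenvalues of $s_0$ have absolute value $1$. ∎
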